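\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newcommand{\bpf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\Gm}{\Gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Pencils of theta functions and a characterization of abelian varieties of bounded degree by fibering gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a complex abelian variety of dimension $g\ge3$ with $\End X=\bbZ$, and let $N$ be the least degree of an isogeny from $X$ to a principally polarized abelian variety. We prove that the general member of every pencil of divisors on $X$, however singular, has covering gonality at least a constant times a positive power of $N$. In particular the fibering gonality of $X$ tends to infinity with $N$, although its covering gonality is an isogeny invariant. The proof rests on an inequality for the ramification of the maps of small degree from curves lying in members of a pencil.
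\end{abstract}

\section{Introduction}

A complex abelian variety $X$ of dimension $g$ with $\End X=\bbZ$ carries a unique primitive polarization $L_0$. We call
$$N=N(X):=h^0(L_0)=L_0^g/g!$$
the {\it degree} of $X$. It is the least degree of an isogeny from $X$ to a principally polarized abelian variety (ppav).

The best understood ppavs are those generated by curves of small degree, and they can be recognized from linear systems of theta functions. Krichever \cite{kr} characterized Jacobians by a trisecant of the Kummer variety, that is, by a special pencil of theta functions of the second order. Grushevsky and Krichever \cite{gk} studied the corresponding problem for Prym varieties by means of a pair of quadrisecants. They asked how far such geometric conditions can be used to distinguish more general abelian varieties.

Here we consider the question of what distinguishes ppavs, and the varieties close to them, within an isogeny class. The {\it covering gonality} of a variety is the least gonality of a curve through a general point. For very general abelian varieties it grows with $g$, by the work of Voisin \cite{v1} and Martin \cite{ma}. However, it does not change under isogenies, and so it does not see $N$. Voisin \cite{v2} introduced the finer {\it fibering gonality}, the least gonality of the general fiber of a rational fibration in curves. It lies between the covering gonality and the {\it degree of irrationality} \cite{bdelu}, which is the least degree of a dominant rational map to $\bbP^g$.

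For very general abelian surfaces all three numbers are at most $4$, whatever $N$ is, by a theorem of Chen \cite{ch}. For $g\ge3$, Colombo, Martin, Naranjo and Pirola \cite{cmnp} proved that the degree of irrationality of a very general abelian variety is at least $(3g+1)/2$. The case of Jacobians and Pryms is studied in \cite{mr}. The lower bounds in \cite{v1,ma,cmnp} come from rational equivalence of zero-cycles and are independent of $N$. Whether even the largest of the three invariants grows with $N$ is asked in \cite{cmnp,cm}.

In this paper we prove that the fibering gonality grows with $N$. In fact no fibration in curves is needed: it suffices that one non-constant rational function is constant on the curves.

The paper is organized as follows. In section 2 we show that the subvarieties of small degree in $X$ and $X\times X$ are translates of abelian subvarieties. In section 3 this is used to bound the multiplicities of theta functions along curves. In section 4 we prove the inequality for ramification, and in section 5 we deduce from it the following statement.

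\begin{theo}[Main theorem]\label{main}
For every $g\ge3$ there is a constant $c>0$ with the following property. Let $X$ be a complex abelian variety of dimension $g$ and degree $N$ with $\End X=\bbZ$. Suppose that one of the following conditions holds for a positive integer $d$.

$(A)$ There is a dominant generically finite rational map of degree at most $d$ from $X$ to a uniruled variety.

$(B)$ There is a rational fibration of $X$ whose general fiber is a curve of gonality at most $d$.

$(C)$ There is a non-constant rational function $u$ on $X$ such that a general point of $X$ lies on an irreducible curve along which $u$ is constant, and whose normalization has a map of degree at most $d$ onto a curve of genus $0$ or $1$.

\noindent Then
\begin{equation}\label{bound}
d\ \ge\ c\,N^{(g-2)/(4g^4)}.
\end{equation}
Conversely, all three conditions hold for $d=2^g\,g!\,N$.
\end{theo}

Thus each of the three conditions, with $d$ bounded, characterizes the varieties of bounded degree among those with $\End X=\bbZ$. In particular the theorem applies to a very general abelian variety with a polarization of any given type. By Chen's theorem it fails for $g=2$.

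\begin{cor}[Covers of Jacobians and Pryms]
Let $P$ be a ppav of dimension $g\ge3$ with $\End P=\bbZ$, and let $X_n\to P$ be a connected cyclic unramified cover of degree $n$. Then the covering gonality of $X_n$ is that of $P$, while its fibering gonality is at least $c\,n^{(g-2)/(4g^4)}$. In particular, in each dimension $g\ge3$ there are abelian varieties of covering gonality $2$ and arbitrarily large fibering gonality.
\end{cor}
\bpf The pullback of the principal polarization has type $(1,\dots,1,n)$, so $N(X_n)=n$. Moreover $\End X_n=\bbZ$, and the main theorem applies. There are isogenies between $X_n$ and $P$ in both directions, and gonality does not increase when a curve is replaced by its image. For the last statement take $P$ to be the Jacobian of a very general hyperelliptic curve. \epf

Condition $(B)$ implies $(C)$, and the case $(C)$ is the heart of the theorem. The difficulty is that $u$ is a ratio of theta functions of arbitrarily high order, with an arbitrary base locus. A curve in a level set of $u$ meets the other level sets only at the base points. We show that one can impose on a theta function the fraction $1-\e$ of these base conditions and still keep the fraction $\e$ of all sections. On $X\times X$ this leaves room for vanishing of relative order $\e^{2/g}$ along the diagonal, and the diagonal detects ramification. For $g\ge3$ this order is much larger than $\e$, which forces the ramification to be small.

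Several ingredients are borrowed. Lemma \ref{gap} is a form of the zero estimates of Philippon \cite{ph} and Faltings \cite{fa}, which were applied to local positivity in \cite{ekl,na}. Lemma \ref{lc} is a variant of the results of Koll\'ar and of Ein and Lazarsfeld \cite{el1} on singularities of theta divisors. The comparison of a base locus with the canonical class is the classical method of Noether and Fano. The closest earlier result that we know is that of Ein and Lazarsfeld \cite{el2}, who showed that the {\it genus} of a pencil on a K3 surface of Picard number one grows with the degree.

The theorem gives no information for $N=1$, and so it does not answer the question of \cite{gk} on stratifying the moduli space of ppavs by secants. We do not expect the exponent in (\ref{bound}) to be optimal, and it would be interesting to find the true one.

\section{Subvarieties of small degree}

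\noindent{\bf Notations.} From now on $X$ is as in the main theorem. It is simple, and its N\'eron--Severi group is generated by $L_0$. We use the real class
$$\theta:=N^{-1/g}\,c_1(L_0),\qquad \theta^g=g!\,.$$
Every ample line bundle $L$ has class $m\theta$ for a real number $m\ge N^{1/g}$, and then $h^0(L)=m^g$. On $X^2$ we use the class $\theta_1+\theta_2$, the sum of the two pullbacks of $\theta$. The degree $\deg Y$ of a subvariety of $X$ or $X^2$ is always taken with respect to these classes. Subvarieties are irreducible. A {\it coset} is a translate of an abelian subvariety, possibly a point. The letter $c$ denotes a positive constant that depends only on $g$ and may change from one formula to the next.

The pullbacks $\theta_\pm$ of $\theta$ under the sum and the difference maps $X^2\to X$ are nef, and
\begin{equation}\label{par}
\theta_++\theta_-=2\theta_1+2\theta_2 .
\end{equation}

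Let $\pi:\Gm\to\Gm_0$ be a map of degree $d$ of smooth connected projective curves, with ramification divisor $R_\pi$. The fiber product is a reduced divisor on $\Gm\times\Gm$, and we write
\begin{equation}\label{fib}
\Gm\times_{\Gm_0}\Gm=\Delta+\sum_i B_i ,
\end{equation}
where $\Delta$ is the diagonal and the $B_i$ are irreducible. The two projections $B_i\to\Gm$ have the same degree $n_i$, because their compositions with $\pi$ agree. Near a point of $\Delta$ with ramification index $e$, the divisor (\ref{fib}) has the equation $v_1^e=v_2^e$. Hence
\begin{equation}\label{fib2}
\sum_i n_i=d-1,\qquad \sum_i B_i\cdot\Delta=\deg R_\pi .
\end{equation}

The goal of this section is the following statement.

\begin{prop}\label{coset}
A subvariety of $X$ or of $X^2$ which is not a coset has degree at least $c\,N^{1/(2g^2)}$.
\end{prop}

\begin{lem}\label{sums}
Let $Y\subset X$ be a subvariety with $0<\dim Y<g$. Then $\deg Y\ge c$. Moreover, there is a $g$-dimensional subvariety $W\subset X^2$ whose two projections are $X$ and $Y$, with $\deg W\le c\,(\deg Y)^g$.
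\end{lem}
\bpf For subvarieties of a simple abelian variety one has
$$\dim(Y+Y')=\min(g,\dim Y+\dim Y'),$$
see \cite{de}. Let $e=\dim Y$ and $Y_1=Y$. Given $Y_j$, consider the sum map $Y_j\times Y\to X$. If $\dim Y_j+e<g$, this map is generically finite onto its image, and we let $Y_{j+1}$ be the image. If $\dim Y_j+e>g$, the map is surjective, and we let $Y_{j+1}$ be a component of a general fiber, embedded in $X$ by the first projection. In both cases $\deg Y_{j+1}$ is at most the value on $Y_j\times Y$ of a monomial in $\theta_+$ and $\theta_1$. By (\ref{par}) we get $\deg Y_{j+1}\le c\deg Y_j\deg Y$.

Since $\dim Y_j\equiv je$ modulo $g$, for some $j<g$ we reach $\dim Y_j+e=g$. Put
$$W:=\{(y'+y,\ y):\ y'\in Y_j,\ y\in Y\}.$$
It has the required projections, and (\ref{par}) gives
$$g!\le\theta_1^g\cdot W\le\deg W\le c\,(\deg Y)^{j+1}.$$
This bounds $\deg Y$ from below. The exponent $j+1$ can then be replaced by $g$ at the cost of changing the constant. \epf

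We now use Theorem 3.1 of Ein, K\"uchle and Lazarsfeld \cite{ekl}. It says that if an ample line bundle $L$ on a projective variety satisfies $L^r\cdot Y\ge(r\alpha)^r$ for all subvarieties $Y$ of all dimensions $r\ge1$, then its Seshadri constant at a very general point is at least $\alpha$. By Lemma \ref{sums} and the homogeneity of $X$, the Seshadri constant of $\theta$ at $0$ is bounded below in terms of $g$. Thus every morphism $\chi$ from a smooth connected projective curve to $X$ which is not identically zero satisfies
\begin{equation}\label{sesh}
\#\chi^{-1}(0)\le c\,\deg\chi^*\theta .
\end{equation}

\begin{lem}\label{branch}
Let $W\subset X^2$ be a $g$-dimensional subvariety which dominates the first factor and is not a coset. Then $N^{1/g}\le c\,(\deg W)^2$.
\end{lem}
\bpf Let $W'\to X$ be the normalization of the first factor in the function field of $W$. It is a finite map of degree $d\le\deg W$. Suppose its branch divisor $D$ is empty. Then by purity of the branch locus $W'$ is unramified over $X$, and so it is an abelian variety. The rational map $W'\dashrightarrow X^2$ is then a homomorphism followed by a translation, and $W$ is a coset. Therefore $D\ne\emptyset$, and $\theta^{g-1}\cdot D\ge N^{1/g}$.

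Let $\Gm_0\subset X$ be the intersection of $g-1$ general members of $|L_0^3|$, and write its class as $\lambda\theta^{g-1}$. Its preimage $\Gm\subset W'$ is a smooth connected curve, and $\pi:\Gm\to\Gm_0$ is branched over each of the $\lambda\theta^{g-1}\cdot D$ points of $\Gm_0\cap D$. The second projection gives a morphism $\varphi:\Gm\to X$ that is injective on a general fiber of $\pi$, and
$$\deg\varphi^*\theta\le\lambda\,\theta_1^{g-1}\theta_2\cdot W\le\lambda\deg W.$$
On the normalization of each curve $B_i$ in (\ref{fib}) consider the map $\chi_i(x,y)=\varphi(x)-\varphi(y)$. It is not identically zero, and $\deg\chi_i^*\theta\le4n_i\deg\varphi^*\theta$ by (\ref{par}). Each ramification point of $\pi$ gives a zero of some $\chi_i$. Summing (\ref{sesh}) over $i$ we obtain $\lambda\theta^{g-1}\cdot D\le c\,d\,\lambda\deg W$, and the lemma follows. \epf

\noindent{\it Proof of Proposition \ref{coset}.} If $Y\subset X$ is not a coset, then neither is the variety $W$ of Lemma \ref{sums}, and Lemma \ref{branch} gives $N^{1/g}\le c\,(\deg Y)^{2g}$.

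Now let $W\subset X^2$ not be a coset. Let $Y$ be its first projection, and let $Y'\subset X$ be a component of a general fiber of $W\to Y$. Put $a=\dim Y$ and $b=\dim Y'$. Then
$$\deg W\ge\theta_1^a\theta_2^b\cdot W\ge\deg Y\deg Y'.$$
Both factors are bounded below by Lemma \ref{sums}. If $a$ or $b$ lies strictly between $0$ and $g$, we conclude by the case already treated. Otherwise $(a,b)=(g,0)$, since in the three remaining cases $W$ is a coset, and Lemma \ref{branch} applies. \epf

\section{Multiplicities of theta functions}

Let $s\ne0$ be a section of an ample line bundle $L$ on an abelian variety. We write $\partial^\alpha s$ for its derivatives along constant vector fields, taken in a local trivialization of $L$. Two facts about them will be used.

First, if $s$ has multiplicity exactly $\nu$ at a general point of a subvariety $Y$, then the derivatives $\partial^\alpha s|_Y$ with $|\alpha|=\nu$ are global sections of $L|_Y$, and one of them is non-zero.

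Second, for $j\ge1$ let $I_j(s)$ be the ideal sheaf generated by the derivatives of order less than $j$. Its zero set is the locus where $s$ has multiplicity at least $j$. The sheaf $I_j(s)\otimes L$ is a quotient of the bundle of differential operators $L\to L$ of order less than $j$, and this bundle is an iterated extension of trivial bundles. Hence $I_j(s)\otimes L$ is a quotient of a nef bundle. Since $L^2$ is globally generated and $H^1(L^2)=0$, it also follows that $I_j(s)\otimes L^3$ is globally generated.

\begin{lem}\label{gap}
There is a constant $c_1=c_1(g)$ such that the following holds whenever
\begin{equation}\label{eps}
c_1N^{-1/(4g^3)}\le\e<1 .
\end{equation}
Let $s\neq0$ be a section of a line bundle of class $m\theta$ on $X$, or of class $m(\theta_1+\theta_2)$ on $X^2$, where $m>0$. Then every irreducible curve along which $s$ has multiplicity greater than $\e m$ lies in a proper coset. In particular, in the case of $X$ there are only finitely many points of multiplicity greater than $\e m$.
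\end{lem}
\bpf Denote the line bundle by $L$, the curve by $Y$, and the dimension of the ambient variety by $n$. After replacing $s$ by a power we may assume that $\mu:=\lfloor\e m/n\rfloor\ge\e m/(2n)$. For $0\le j\le n$ put $J_j:=I_{\max(1,j\mu)}(s)$. Choose components $W_j$ of the zero sets of the $J_j$ such that
$$Y\subset W_n\subset\dots\subset W_0 .$$
Their dimensions are less than $n$, so $W_j=W_{j+1}=:W$ for some $j$. Let $p$ be the codimension of $W$. All elements of $J_j$ vanish to order at least $\mu$ along $W$. Therefore $W$ is a component, of multiplicity at least $\mu^p$, of the intersection of $p$ general sections of $J_j\otimes L^3$. The refined B\'ezout theorem \cite[\S\S12.2--12.3]{fu} gives
$$\mu^p\,L^{n-p}\cdot W\le3^pL^n .$$
Thus $\deg W\le c\,\e^{-2g}\le c\,c_1^{-2g}N^{1/(2g^2)}$. For $c_1$ large, $W$ is a coset by Proposition \ref{coset}. The last statement holds because $X$ is simple. \epf

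\begin{lem}\label{lc}
Suppose that (\ref{eps}) holds for some $\e$. Let $s\ne0$ be a section of an ample line bundle of class $m\theta$ on $X$. Let $\rho:\wt X\to X$ be a birational morphism from a smooth projective variety, and write $K_{\wt X}=\sum a_EE$, where $E$ runs over the exceptional divisors. Then for each such $E$
$$\ord_E s\le m(a_E+1)\le2ma_E .$$
\end{lem}
\bpf The second inequality holds since $a_E\ge1$. Let $D$ be the divisor of $s$. If the first inequality fails, the multiplier ideal $\mathcal J(\gamma D)$ is non-trivial for some rational $\gamma<1/m$. By Lemma \ref{gap}, $\gamma D$ has multiplicity less than $1$ outside of a finite set, so the zero set of $\mathcal J(\gamma D)$ is finite \cite[Prop.~9.5.13]{la}.

Let $[j]$ be multiplication by $j$ on $X$. It is unramified, so the zero set of $\mathcal J_j:=\mathcal J(\gamma[j]^*D)$ is finite and has at least $j^{2g}$ points. Let $k$ be the least integer with $kN^{1/g}>j^2\gamma m$. Then $L_0^k-\gamma[j]^*D$ is ample, and the Nadel vanishing theorem \cite[Th.~9.4.8]{la} gives $H^1(L_0^k\otimes\mathcal J_j)=0$. Hence
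$$j^{2g}\le h^0(L_0^k)\le\left(j^2\gamma m+N^{1/g}\right)^g .$$
Since $\gamma m<1$, this is false for large $j$. \epf

\section{An inequality for ramification}

\noindent{\bf Setup.} Fix a rational number $\e$ satisfying (\ref{eps}). Consider a linear system without fixed components in $|L|$, where $L$ is ample of class $m\theta$. Choose a non-zero section $s_0$ belonging to this system, and let $\fa$ be the ideal sheaf generated by its derivatives of order at most $\e m$. By Lemma \ref{gap} the zero set $\Sigma$ of $\fa$ is finite, possibly empty.

Choose a birational morphism $\rho:\wt X\to X$ from a smooth projective variety which resolves the linear system, makes $\fa$ invertible, and factors through the blow-up of the points of $\Sigma$. We write
$$\rho^*L=M+F,\qquad \fa\cdot\cO_{\wt X}=\cO_{\wt X}(-G),\qquad K:=K_{\wt X}=\sum a_EE,$$
where $M$ is the moving part and $F$ the fixed part of the system. The divisors $F,G,K$ are effective and exceptional, and $G$ lies over $\Sigma$.

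By Cramer's rule a constant vector field on $X$ lifts to $\wt X$ with a pole of order at most $a_E$ along $E$. So for every local function $f$ on $X$ and every exceptional divisor $E$ we have
\begin{equation}\label{der}
\ord_E\partial^\alpha f\ge\ord_Ef-|\alpha|(a_E+1)\ge\ord_Ef-2|\alpha|\,a_E .
\end{equation}
Applying Lemma \ref{lc} and (\ref{der}) to $s_0$, we get the inequalities of divisors
\begin{equation}\label{divs}
F\le2mK,\qquad G\le2mK,\qquad F-G\le2\e mK .
\end{equation}

\begin{prop}\label{ram}
Let $\Gm$ be the normalization of an irreducible curve in $\wt X$ that is not contained in the exceptional locus of $\rho$. Let $\pi:\Gm\to\Gm_0$ be a map onto a smooth curve, of degree
\begin{equation}\label{dsmall}
d\le\e^{2/g-1}/200 .
\end{equation}
Then
\begin{equation}\label{ramineq}
\deg R_\pi\le\frac34\,K\cdot\Gm+\frac{M\cdot\Gm}{\e m}\,.
\end{equation}
\end{prop}

The rest of the section is the proof. Put $t:=\e^{2/g}/2$. Since $d\ge1$, condition (\ref{dsmall}) implies that $\e\le t/2$ and $\e\le1/200$.

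\medskip
\noindent{\bf Auxiliary theta functions.} Let $k$ be a large integer such that $\e k$ is an integer, and set
$$q:=km,\qquad \tau:=\lceil tq\rceil,\qquad U:=H^0\left(X,L^k\otimes\fa^{(1-\e)k}\right).$$

\begin{lem}\label{aux}
For $k$ large enough the following holds.
\begin{itemize}
\item[(i)] Some non-zero element of $U\otimes U\subset H^0(X^2,L^k\boxtimes L^k)$ has multiplicity at least $\tau$ along the diagonal.
\item[(ii)] For every set $T\subset X$ of at most $4^g$ points, some non-zero element of $U$ has multiplicity at least $\tau$ at all points of $T$.
\end{itemize}
\end{lem}
\bpf The sheaf $\fa\otimes L$ is a quotient of a nef bundle, so $\rho^*L-G$ is nef. Its top self-intersection is $L^g-e(\fa)$, where $e(\fa)$ is the sum of the Samuel multiplicities of $\fa$ at the points of $\Sigma$. Thus $e(\fa)\le g!\,m^g$, and the colength of $\fa^{(1-\e)k}$ is at most $((1-\e)^g+o(1))q^g$. Since $h^0(L^k)=q^g$ and $1-(1-\e)^g>\e$, for large $k$ we have
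$$\dim U\ge\e q^g .$$
The normal bundle of the diagonal is trivial. Hence the number of linear conditions in (i) is at most
$$\binom{\tau+g-1}{g}h^0(L^{2k})=\left(\frac{(2t)^g}{g!}+o(1)\right)q^{2g}=\left(\frac{\e^2}{g!}+o(1)\right)q^{2g},$$
which is less than $(\dim U)^2$. The number of conditions in (ii) is at most
$$4^g\binom{\tau+g-1}{g}=\left(\frac{2^g\e^2}{g!}+o(1)\right)q^g,$$
which is less than $\dim U$. \epf

Fix such a $k$, and denote by $\varphi:\Gm\to X$ the natural map. It is birational onto its image. Consider on $\Gm$ the divisor with real coefficients
$$Z:=\big((1-\e)kG-2\e qK\big)\big|_\Gm .$$
By (\ref{der}), at every point $x\in\Gm$ we have
\begin{equation}\label{Zord}
\ord_x\varphi^*(\partial^\alpha f)\ge\ord_xZ\qquad\text{for all } f\in U,\ \ |\alpha|\le\e q .
\end{equation}
We also have $\ord_xZ\le0$ whenever $\varphi(x)\notin\Sigma$. Finally, (\ref{divs}) gives
\begin{equation}\label{Zdeg}
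\deg\varphi^*L^k-\deg Z=\big(kM+k(F-G)+\e kG+2\e qK\big)\cdot\Gm\le q\kappa,
\end{equation}
where
$$\kappa:=6\e\,K\cdot\Gm+\frac{M\cdot\Gm}{m}\ge0 .$$

\medskip
\noindent{\bf Components of the fiber product.} We estimate the terms $B_i\cdot\Delta$ in (\ref{fib2}) one at a time.

\begin{lem}\label{pair}
Each component $B_i$ in (\ref{fib}) has at least one of the following properties.
\begin{itemize}
\item[(a)] $(t-\e)\,B_i\cdot\Delta\le2n_i\kappa$.
\item[(b)] $B_i$ is the graph of an involution $\iota$ of $\Gm$, and $\varphi\circ\iota=w-\varphi$ for some $w\in X$.
\end{itemize}
\end{lem}
\bpf Let $s\in U\otimes U$ be the section given by Lemma \ref{aux}(i), and let $\nu$ be its multiplicity along the curve $(\varphi\times\varphi)(B_i)\subset X^2$.

Suppose first that $\nu\le\e q$. Some derivative $\partial^\alpha s$ of order $\nu$ defines a non-zero section $\sigma$ of the pullback of $L^k\boxtimes L^k$ to the normalization of $B_i$. Locally on $\Gm\times\Gm$, using a product of trivializations of $L^k$, the section $\sigma$ is the restriction of the holomorphic function
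$$h:=(\varphi\times\varphi)^*\partial^\alpha s .$$
This function is a sum of products $\varphi^*(\partial^{\alpha'}f')(x)\cdot\varphi^*(\partial^{\alpha''}f'')(y)$ with $f',f''\in U$ and $|\alpha'|+|\alpha''|=\nu$. It also vanishes to order at least $\tau-\nu$ along $\Delta$. The diagonal and the fibers of the two projections $p_1,p_2$ are distinct prime divisors on the smooth surface $\Gm\times\Gm$. So by (\ref{Zord})
$${\rm div}\,h\ \ge\ p_1^*Z+p_2^*Z+(\tau-\nu)\Delta .$$
Restricting to $B_i$ and counting the zeros of $\sigma$, we get
$$2n_i\deg\varphi^*L^k\ \ge\ 2n_i\deg Z+(\tau-\nu)\,B_i\cdot\Delta .$$
Since $\tau-\nu\ge(t-\e)q$, property (a) follows from (\ref{Zdeg}).

Suppose now that $\nu>\e q$. By Lemma \ref{gap} the image of $B_i$ lies in a proper coset in $X^2$. Since $\End X=\bbZ$, there are coprime integers $a,b$ such that $a\varphi(x)-b\varphi(y)$ is constant for $(x,y)\in B_i$. The pullbacks of $\theta$ under $a\varphi(x)$ and $b\varphi(y)$ have degrees $a^2n_i\deg\varphi^*\theta$ and $b^2n_i\deg\varphi^*\theta$. These must be equal, so $a^2=b^2=1$. Thus on $B_i$ we have
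$$\varphi(y)=w\pm\varphi(x)$$
for some $w\in X$. If the sign is plus, then $w\ne0$, because $\varphi$ is birational onto its image and $B_i\ne\Delta$. Then $B_i$ is disjoint from $\Delta$, and (a) holds. If the sign is minus, the involution $z\mapsto w-z$ preserves $\varphi(\Gm)$. It lifts to $\Gm$, and (b) holds. \epf

In case (b) we have $n_i=1$, and $B_i\cdot\Delta$ is the number of fixed points of $\iota$.

\begin{lem}\label{fixed}
In case (b) let $r_i$ be the number of fixed points of $\iota$ that do not lie over $\Sigma$. Then $(t-\e)r_i\le\kappa$. The number of fixed points lying over $\Sigma$, summed over all the components of type (b), is at most $K\cdot\Gm/(g-1)$.
\end{lem}
\bpf A fixed point $x$ satisfies $2\varphi(x)=w$. Let $s\in U$ be the section given by Lemma \ref{aux}(ii) for the set $T=\{z\in X:2z=w\}$. By Lemma \ref{gap} its multiplicity $\nu$ along $\varphi(\Gm)$ is at most $\e q$. A derivative of order $\nu$ gives a non-zero section of $\varphi^*L^k$, whose divisor is at least $Z$ by (\ref{Zord}). At each of the $r_i$ points it vanishes to order at least $\tau-\nu$, while the coefficient of $Z$ there is not positive. Therefore
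$$\deg\varphi^*L^k\ge\deg Z+(\tau-\nu)r_i,$$
and the first statement follows from (\ref{Zdeg}).

A fixed point determines $w$, and $w$ determines $\iota$. So different components of type (b) have disjoint sets of fixed points, and it remains to bound $\#\varphi^{-1}(\Sigma)$. Let $E_\Sigma$ be the pullback to $\wt X$ of the exceptional divisor of the blow-up of $\Sigma$. Then $K\ge(g-1)E_\Sigma$, and $\#\varphi^{-1}(\Sigma)\le E_\Sigma\cdot\Gm\le K\cdot\Gm/(g-1)$. \epf

\noindent{\it Proof of Proposition \ref{ram}.} By (\ref{fib2}) and the last two lemmas,
$$\deg R_\pi\le\frac{K\cdot\Gm}{g-1}+\frac{2(d-1)\kappa}{t-\e}\,.$$
We have $g\ge3$. From $t-\e\ge t/2$ and (\ref{dsmall}) we get $2d/(t-\e)\le8d\,\e^{-2/g}\le1/(25\e)$. Hence
$$\deg R_\pi\le\left(\frac12+\frac6{25}\right)K\cdot\Gm+\frac{M\cdot\Gm}{25\,\e m}\,,$$
which implies (\ref{ramineq}). \epf

\begin{rem}
The hypothesis $g\ge3$ was used twice. It makes the right-hand side of (\ref{dsmall}) large for small $\e$, and it makes the coefficient $1/(g-1)$ in Lemma \ref{fixed} less than $1$. The second use reflects the fact that the singularities of the Kummer variety are terminal exactly when $g\ge3$. The maps of degree $4$ constructed in \cite{ch} for $g=2$ factor through the Kummer surface.
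\end{rem}

\section{Pencils of small gonality}

We now prove the main theorem, starting with its last statement. The bundle $L_0^2$ is globally generated, so $g+1$ general sections of it define a finite map $X\to\bbP^g$ of degree $2^gg!\,N$. This gives $(A)$. The components of the preimages of the lines through a point give $(B)$. Condition $(B)$ implies $(C)$ with the same $d$, since we can take for $u$ any non-constant function on the base of the fibration.

It remains to deduce (\ref{bound}) from $(C)$ and from $(A)$. For $(A)$ only, we need two results of birational geometry. By \cite{bchm}, a uniruled variety is birational to a Mori fiber space with $\mathbb Q$-factorial terminal singularities. By \cite{bi}, Fano varieties of dimension $g$ with terminal singularities form a bounded family. So there is an integer $r=r(g)>0$ such that $-rK_Y$ is a very ample Cartier divisor for every such Fano variety $Y$.

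Increase the constant $c_1$ of Lemma \ref{gap} so that $c_1>r$, and choose a rational number $\e$ with
$$c_1N^{-1/(4g^3)}\le\e\le2c_1N^{-1/(4g^3)} .$$
We will show that $d>\e^{2/g-1}/200$, which gives (\ref{bound}). Assume on the contrary that (\ref{dsmall}) holds. Then $\e<1$, so (\ref{eps}) is satisfied and the results of section 4 apply.

\medskip
\noindent{\bf Condition $(C)$.} Apply the setup of section 4 to the pencil spanned by the divisors of zeros and poles of $u$. Take a very general point of $\wt X$. Let $\Gm$ be the normalization of a curve through it as in $(C)$, and let $\pi:\Gm\to\Gm_0$ be the map of degree at most $d$ onto a curve of genus $0$ or $1$.

Since $u$ is constant on $\Gm$, we have $M\cdot\Gm=0$. By (\ref{divs}),
$$0<\rho^*L\cdot\Gm=F\cdot\Gm\le2m\,K\cdot\Gm,$$
so $K\cdot\Gm>0$. The maps from smooth curves to $\wt X$ form countably many families. By generic smoothness, a curve through a very general point therefore has a normal sheaf that is generically generated by its sections. The degree $2g(\Gm)-2-K\cdot\Gm$ of this sheaf is thus non-negative. Now the Riemann--Hurwitz formula and Proposition \ref{ram} give
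$$K\cdot\Gm\le2g(\Gm)-2\le\deg R_\pi\le\frac34\,K\cdot\Gm,$$
which is a contradiction.

\medskip
\noindent{\bf Condition $(A)$.} Let $f:X\dashrightarrow Y$ be the given map. We may assume that $Y\to S$ is a Mori fiber space with terminal singularities. If $\dim S>0$, its general fibers are covered by rational curves. The preimages of these curves, together with a non-constant function on $S$, satisfy $(C)$, which we have just excluded.

So $Y$ is a Fano variety. Apply the setup of section 4 to the linear system on $X$ induced by $|-rK_Y|$. Then $f$ becomes a morphism on $\wt X$, and $M=f^*(-rK_Y)$. Let $\Gm_0$ be the intersection of $g-1$ general members of $|-rK_Y|$, and let $\Gm\subset\wt X$ be its preimage. By Bertini's theorem both are smooth connected curves, and $\Gm_0$ lies in the smooth locus of $Y$. The map $\pi:\Gm\to\Gm_0$ has degree at most $d$, and the adjunction formula on $\wt X$ and on $Y$ gives
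$$\deg R_\pi=K\cdot\Gm+\frac{M\cdot\Gm}{r}\,.$$
Here $K\cdot\Gm\ge0$ and $M\cdot\Gm>0$. Since $m\ge N^{1/g}$, we also have $\e m\ge c_1>r$. This contradicts (\ref{ramineq}), and the proof of the main theorem is complete. \epf

\begin{thebibliography}{99}

\bibitem{bdelu} F. Bastianelli, P. De Poi, L. Ein, R. Lazarsfeld, B. Ullery, {\it Measures of irrationality for hypersurfaces of large degree}, Compos. Math. {\bf 153} (2017), 2368--2393.

\bibitem{bi} C. Birkar, {\it Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. {\bf 193} (2021), 347--405.

\bibitem{bchm} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem{ch} N. Chen, {\it Degree of irrationality of very general abelian surfaces}, Algebra Number Theory {\bf 13} (2019), 2191--2198.

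\bibitem{cm} N. Chen, O. Martin, {\it A primer on measures of irrationality}, arXiv:2509.03783.

\bibitem{cmnp} E. Colombo, O. Martin, J.C. Naranjo, G.P. Pirola, {\it Degree of irrationality of a very general abelian variety}, arXiv:1906.11309.

\bibitem{de} O. Debarre, {\it Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. {\bf 467} (1995), 187--197.

\bibitem{ekl} L. Ein, O. K\"uchle, R. Lazarsfeld, {\it Local positivity of ample line bundles}, J. Differential Geom. {\bf 42} (1995), 193--219.

\bibitem{el1} L. Ein, R. Lazarsfeld, {\it Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. {\bf 10} (1997), 243--258.

\bibitem{el2} L. Ein, R. Lazarsfeld, {\it The Konno invariant of some algebraic varieties}, Eur. J. Math. {\bf 6} (2020), 420--429.

\bibitem{fa} G. Faltings, {\it Diophantine approximation on abelian varieties}, Ann. of Math. {\bf 133} (1991), 549--576.

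\bibitem{fu} W. Fulton, Intersection theory. Second edition, Springer, Berlin, 1998.

\bibitem{gk} S. Grushevsky, I. Krichever, {\it Integrable discrete Schr\"odinger equations and a characterization of Prym varieties by a pair of quadrisecants}, arXiv:0705.2829.

\bibitem{kr} I. Krichever, {\it Characterizing Jacobians via trisecants of the Kummer variety}, Ann. of Math. {\bf 172} (2010), 485--516.

\bibitem{la} R. Lazarsfeld, Positivity in algebraic geometry II. Springer, Berlin, 2004.

\bibitem{ma} O. Martin, {\it On a conjecture of Voisin on the gonality of very general abelian varieties}, arXiv:1902.01311.

\bibitem{mr} F. Moretti, A. Rojas, {\it Picard bundles and the degree of irrationality of Jacobians and Pryms}, arXiv:2605.18469.

\bibitem{na} M. Nakamaye, {\it Seshadri constants on abelian varieties}, Amer. J. Math. {\bf 118} (1996), 621--635.

\bibitem{ph} P. Philippon, {\it Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France {\bf 114} (1986), 355--383.

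\bibitem{v1} C. Voisin, {\it Chow rings and gonality of general abelian varieties}, Ann. H. Lebesgue {\bf 1} (2018), 313--332.

\bibitem{v2} C. Voisin, {\it On fibrations and measures of irrationality of hyper-K\"ahler manifolds}, arXiv:2201.07037.

\end{thebibliography}
\end{document}
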